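\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Boundaries of Locally Convex Hypersurfaces]{Boundaries of Strictly Locally Convex Hypersurfaces in Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Existence theorems for strictly locally convex hypersurfaces of prescribed curvature and boundary assume a subsolution. We give a necessary and sufficient condition on the boundary for one to exist when the prescribed curvature is small, in every dimension and in the three space forms. In Euclidean space we also classify the spanning hypersurfaces up to deformation. For a generic space curve the condition is a finite tiling problem. Finally, we show that the boundary of a positively curved surface of any positive genus can have nowhere vanishing torsion. These results answer two questions of Rosenberg.
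\end{abstract}

\maketitle

\section{Introduction}

Let $N^{n+1}(K)$, $n\ge2$, denote Euclidean space, the open hemisphere or hyperbolic space, according as $K=0$, $1$ or $-1$. In polar coordinates its metric is $d\rho^2+\phi^2(\rho)\,\sigma$, where $\sigma$ is the metric of $\Sp^n$ and $\phi=\rho$, $\sin\rho$ or $\sinh\rho$. The map $(z,\rho)\mapsto z\,\phi(\rho)/\phi'(\rho)$ identifies $N^{n+1}(K)$ with $\R^{n+1}$ if $K\ge0$, and with the open unit ball if $K=-1$. It takes geodesics to straight lines, so it preserves strict local convexity. We work in this model throughout.

Given a closed $(n-1)$-dimensional submanifold $\Gamma$ and a constant $\psi>0$, the Plateau problem asks for a strictly locally convex hypersurface $\Sigma$ such that
\begin{equation}\label{plateau}
f(\kappa[\Sigma])=\psi,\qquad \partial\Sigma=\Gamma .
\end{equation}
Here $f$ is a smooth symmetric function on the positive cone of $\R^n$. Following \cite{GS04,Sui}, we assume that $f$ is positive and concave, vanishes on the boundary of the cone, and satisfies
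\begin{equation}\label{structure}
f_i>0,\qquad \inf_{\psi_0\le f\le\psi_1}\sum f_i\lambda_i>0,\qquad
\lim_{R\to\infty}f(\lambda_1,\dots,\lambda_{n-1},\lambda_n+R)=\infty
\end{equation}
for all $0<\psi_0<\psi_1$ and all $\lambda$ in the cone. The main example is the $n$th root of the Gauss curvature.

The problem was studied over convex domains by Caffarelli--Nirenberg--Spruck \cite{CNS}, and over general domains by Guan--Spruck \cite{GS93}. We shall use two later theorems.
\begin{itemize}
\item[(A)] If an embedded $\Gamma\subset\R^{n+1}$ bounds a smooth strictly locally convex immersed hypersurface $\Sigma_0$ with $f(\kappa[\Sigma_0])\ge\psi$, then \eqref{plateau} has a smooth immersed solution \cite{GS04}. For the Gauss curvature this is due to Guan--Spruck \cite{GS02} and Trudinger--Wang \cite{TW}, and the solution is homeomorphic to $\Sigma_0$.
\item[(B)] If such a $\Sigma_0\subset N^{n+1}(K)$ is a radial graph over a domain $\Omega\subset\Sp^n$ containing no hemisphere, then \eqref{plateau} has a solution which is a radial graph over $\Omega$ (Sui \cite{Sui}).
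\end{itemize}
See Smith \cite{Smith} for other ambient spaces and curvature functions. All these results assume the subsolution $\Sigma_0$. When $\psi$ is small, any strictly locally convex hypersurface spanning $\Gamma$ is a subsolution. Solvability therefore comes down to the following question.
\begin{quote}
\emph{Which $\Gamma$ bound a strictly locally convex hypersurface?}
\end{quote}

For $n=2$ this was asked by Rosenberg \cite{Ro}, and it is closely related to Problem 26 of Yau \cite{Yau}. Rosenberg observed that the curve must have nonvanishing curvature and self-linking number zero. Gluck--Pan \cite{GP} showed that these conditions are not sufficient. Further restrictions were found by Alexander--Ghomi \cite{AG}, and Alexander--Ghomi--Wong \cite{AGW} proved that only finitely many topological types can span a given $\Gamma$. Ghomi \cite{Gh01} found a sufficient condition, which places $\Gamma$ on an ovaloid. To our knowledge no condition that is both necessary and sufficient was known.

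Rosenberg also asked whether the torsion of such a curve must vanish at four points. Ghomi \cite{Gh17} proved this when the surface is a disc, extending Sedykh's theorem \cite{Se} on convex curves. As far as we know, the case of higher genus has remained open.

Let $\gamma:\Gamma\to\R^{n+1}$ be a smooth immersion of a compact $(n-1)$-manifold without boundary. For a normal vector $\xi$ at $p$, let $\II_p(\xi)$ be the quadratic form $-\ip{D^2\gamma(p)}{\xi}$ on $T_p\Gamma$. A \emph{filling} of $\Gamma$ is a smooth immersion $X:M\to\R^{n+1}$ extending $\gamma$ which is strictly locally convex up to the boundary. Here $M$ is a compact $n$-manifold with $\partial M=\Gamma$ and no closed component. Two fillings are in the same \emph{deformation class} if, after a diffeomorphism which is the identity on $\Gamma$, they are joined by a path of fillings of $\Gamma$.

\begin{defn}\label{ruling}
A \emph{ruling} of $\Gamma$ consists of a continuous orthonormal frame $(\nu,\mu)$ of the normal bundle, and a partition of $\Gamma$ into compact \emph{contact sets} $[p]$ on each of which $\nu$ is constant, such that the following hold.
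\begin{itemize}
\item[(R1)] Each contact set $Z$ has a compact neighborhood $U\subset\Gamma$ such that, for all $p$ close to $Z$, the set of maximum points of $\ip{\gamma}{\nu(p)}$ on $U$ is $[p]$.
\item[(R2)] $\ip{\gamma(p')-\gamma(p)}{\mu(p)}>0$ for $p'\in[p]\setminus\{p\}$, and $\II_p(\nu-\epsilon\mu)>0$ for small $\epsilon>0$.
\item[(R3)] If $[p]=\{p\}$, then $\II_p(\nu)$ is degenerate.
\end{itemize}
\end{defn}

Thus a ruling is a continuous choice of tangent hyperplanes, each of which supports $\Gamma$ near its contact set and cannot be turned any further. The definition involves only $\Gamma$.

\begin{thm}\label{main}
The deformation classes of fillings of $\Gamma$ are in natural bijection with the rulings of $\Gamma$. A filling is homeomorphic to the mapping cylinder of the projection of $\Gamma$ onto the space of contact sets. Each class contains fillings lying in any given neighborhood of the convex hull of $\gamma(\Gamma)$.

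In particular, in each space form $N^{n+1}(K)$, $\Gamma$ bounds a strictly locally convex hypersurface if and only if it has a ruling.
\end{thm}

This removes the subsolution from the hypotheses of (A) and (B).

\begin{cor}\label{pde}
{\rm (i)} Let $\Gamma\subset\R^{n+1}$ be embedded. If $\Gamma$ has a ruling, then \eqref{plateau} is solvable for all small $\psi>0$. Otherwise it is solvable for no $\psi>0$.

{\rm (ii)} Let $\Gamma\subset N^{n+1}(K)$ be a radial graph over $\partial\Omega$, where $\Omega\subset\Sp^n$ is a smooth connected domain containing no open hemisphere. The same alternative holds for radial graphs over $\Omega$, if we admit only those rulings for which the space of contact sets is connected, $\ip{\gamma}{\nu}>0$, and $\mu$ projects radially to a vector pointing into $\Omega$.
\end{cor}

For curves the criterion becomes finite. Call a closed curve in $\R^3$ \emph{generic} if for every plane the orders of contact $m_i\ge2$ at its points of tangency satisfy $\sum(m_i-1)\le3$, with equality for only finitely many planes. These are standard transversality conditions; see \cite{BGM}. In Section 5 we single out certain zeros of the torsion (\emph{tips}) and certain tritangent planes (\emph{triangles}). We join them by families of bitangent planes (\emph{bands}), which are found by integrating an explicit ordinary differential equation. A \emph{tiling} is a choice of such pieces that fit together and cover the curve exactly once.

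\begin{thm}\label{finite}
A generic closed curve in $\R^3$ has finitely many tips, triangles and bands for each of its two orientations. The deformation classes of positively curved surfaces spanning it are in bijection with its tilings. A tiling with $n_1$ tips and $n_3$ triangles corresponds to surfaces of genus $g$, where
\begin{equation}\label{bose}
n_3-n_1=4g-2 .
\end{equation}
\end{thm}

When $g=0$, \eqref{bose} forces the torsion to vanish somewhere. When $g\ge1$ it allows $n_1=0$, and this does occur.

\begin{thm}\label{torsion}
Let $M$ be a compact connected orientable surface with nonempty boundary which is not a disc. Then $M$ has an embedding in $\R^3$ with positive Gauss curvature such that the torsion of the boundary is everywhere positive.

In particular, for every $g\ge1$ there is a simple closed curve of positive torsion which bounds an embedded surface of genus $g$ and positive curvature. By {\rm(A)} it also bounds immersed surfaces of genus $g$ and constant positive curvature.
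\end{thm}

So the four vertex property holds for discs, by \cite{Gh17}, and for no other topological type.

Theorems \ref{main} and \ref{finite} are modeled on Blank's classification of the immersed discs bounded by a plane curve (see \cite{Po}). Maximal convex caps go back to van Heijenoort \cite{vH}. They were used for discs in $\R^3$ by Ghomi \cite{Gh17}, who obtained a Bose-type formula corresponding to the case $g=0$ of \eqref{bose}. The decomposition in Section 2 is analogous to the medial axis, and to the stratification by maximal balls in \cite{KP}. The main new point is the converse: a ruling can always be inflated to a smooth strictly convex hypersurface, and it determines the deformation class. Our criterion does not decide whether a filling can be chosen embedded, and we do not treat Yau's version of the problem, in which the metric is prescribed.

Section 2 assigns a ruling to each filling, and Section 3 constructs fillings from a ruling. Theorem \ref{main} and Corollary \ref{pde} are proved in Section 4, Theorem \ref{finite} in Section 5, and Theorem \ref{torsion} in Section 6.

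\section{Convex caps and the ruling of a filling}

Let $X:M\to\R^{n+1}$ be a filling and $G$ its outer unit normal, so that $\II_p(G(p))>0$ on $\Gamma$. Extend $X$ to a strictly locally convex immersion of $\tilde M$, the union of $M$ and an open collar. Let $\eta$ be the inward unit conormal along $\Gamma$, and put
\[
\xi(p,\theta)=\cos\theta\,G(p)+\sin\theta\,\eta(p).
\]

\subsection{Caps}
The critical points of a height function $\ip X\xi$, $|\xi|=1$, are nondegenerate maxima where $G=\xi$ and nondegenerate minima where $G=-\xi$. A \emph{cap} is a compact component $C$ of a set $\{\ip X\xi\ge c\}\subset\tilde M$ which contains exactly one critical point, lying above the level $c$. This point is the \emph{top} of $C$.

We recall some standard facts \cite{vH}. By Morse theory a cap is a disc. Its level sets are closed strictly locally convex hypersurfaces of hyperplanes. They are ovaloids, by Hadamard's theorem if $n\ge3$ and by the constancy of the turning number if $n=2$. Hence $X$ embeds $C$, and $X(C)$ together with a flat base bounds a convex body. The tangent hyperplane at a point of $C$ meets this body at that point only. A closed half-space which meets the interior of the body and misses the base cuts a cap out of $C$.

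Lowering $c$ slightly gives a cap $C^+$ containing $C$ in its interior. Every half-space close to the one defining $C$ then cuts from $C^+$ a cap close to $C$.

\begin{lemma}\label{maxcap}
Each interior point $q$ of $M$ is the top of exactly one cap $C(q)\subset M$ that meets $\Gamma$. This cap depends continuously on $q$, and shrinks to a point as $q\to\Gamma$.
\end{lemma}

\begin{proof}
Let $C$ be the closure of the union of all caps with top $q$ that lie in the interior of $M$. Suppose its lowest level contains a critical point. That point is a nondegenerate minimum, and the small level spheres around it are the boundaries of our caps. Then $C$ is a compact component of $\tilde M$, which is impossible. So $C$ is a cap. It meets $\Gamma$, since otherwise $C^+$ would lie in the interior of $M$.

Shallower caps miss $\Gamma$, and deeper caps contain points of $\Gamma$ in their interior. Both properties persist when $q$ moves slightly, which gives uniqueness and continuity. The last assertion holds because caps of a fixed small depth exist about every point of $M$.
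\end{proof}

Put $Z(q)=C(q)\cap\Gamma$, and $Z(q)=\{q\}$ for $q\in\Gamma$. Let $q$ be an interior point and $p\in Z(q)$. The interior of $C(q)$ misses $\Gamma$, so $\ip{\gamma}{G(q)}$ has a local maximum at $p$. Also $p$ is not a critical point of $\ip{X}{G(q)}$, and $C(q)\subset M$. Therefore
\begin{equation}\label{angle}
G(q)=\xi(p,\theta)\ \text{ for some }0<\theta<\pi,\qquad \II_p(G(q))\ge0 .
\end{equation}
The pair $(p,\theta)$ determines $q$, because $C(q)$ is the component through $p$ of the set $\{\ip{X-\gamma(p)}{\xi(p,\theta)}\ge0\}$. Write $q=E(p,\theta)$ and $E(p,0)=p$, and let $A\subset\Gamma\times[0,\pi)$ be the set of all pairs obtained in this way. By Lemma \ref{maxcap}, $A$ is compact and $E:A\to M$ is continuous and onto. Call $(p,\theta)\in A$ \emph{regular} if $Z(E(p,\theta))=\{p\}$ and $\II_p(\xi(p,\theta))>0$.

\begin{lemma}\label{regular}
{\rm(i)} If $(p,\theta)\in A$ and $0\le\theta'<\theta$, then $(p,\theta')$ belongs to $A$ and is regular.

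{\rm(ii)} Regular pairs are interior points of $A$ in $\Gamma\times[0,\pi)$.
\end{lemma}

\begin{proof}
(i) We may assume $\theta'>0$. Let $q=E(p,\theta)$. Then $\xi'=\xi(p,\theta')=aG(p)+bG(q)$ with $a,b>0$, so $\II_p(\xi')>0$. Every point $x\ne\gamma(p)$ of the body of $C(q)^+$ satisfies $\ip{x-\gamma(p)}{G(p)}<0$. If in addition $\ip{x-\gamma(p)}{\xi'}\ge0$, it follows that $\ip{x-\gamma(p)}{G(q)}>0$. So this half-space cuts out a cap contained in $\{p\}\cup\operatorname{int}C(q)$, and that cap meets $\Gamma$ exactly at $p$.

(ii) Let $C^+=C(E(p,\theta))^+$, or a small cap with top $p$ if $\theta=0$. On $U=C^+\cap\Gamma$ the function $\ip{\gamma}{\xi(p,\theta)}$ has the unique maximum point $p$, which is nondegenerate. Hence, for $(p',\theta')$ near $(p,\theta)$ with $\theta'>0$, the point $p'$ is the unique maximum point of $\ip\gamma{\xi(p',\theta')}$ on $U$. The corresponding cap through $p'$ meets $\Gamma$ only at $p'$. Its interior is connected, misses $\Gamma$, and contains points of $M$ in the direction $\eta(p')$. So it lies in $M$, and $(p',\theta')\in A$.
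\end{proof}

\subsection{The ruling}
By Lemma \ref{regular} and the compactness of $A$,
\[
A=\{(p,\theta):0\le\theta\le\theta_*(p)\}
\]
for a continuous function $\theta_*:\Gamma\to(0,\pi)$. Indeed, compactness gives upper semicontinuity, and the lemma gives positivity and lower semicontinuity. The regular pairs are exactly those with $\theta<\theta_*(p)$. Define
\[
\nu(p)=\xi(p,\theta_*(p)),\qquad \mu(p)=\partial_\theta\xi(p,\theta_*(p)),\qquad [p]=Z\big(E(p,\theta_*(p))\big).
\]

\begin{prop}\label{necessary}
These data form a ruling. The map $E$ identifies $M$ with the quotient of $A$ obtained by collapsing each set $\{(p',\theta_*(p')):p'\in[p]\}$ to a point.
\end{prop}

\begin{proof}
If $Z(q)$ has more than one point, none of the pairs over $q$ is regular, so all of them have $\theta=\theta_*$. Thus the sets $[p]$ partition $\Gamma$, the field $\nu$ is constant on each, and the fibers of $E$ are as stated. Condition (R3) says that $(p,\theta_*(p))$ is not regular.

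We have $G(p)=\cos\theta_*\,\nu-\sin\theta_*\,\mu$. For $p'\in[p]\setminus\{p\}$, the vector $\gamma(p')-\gamma(p)$ is orthogonal to $\nu$ and has negative inner product with $G(p)$. This is the first part of (R2). The second part follows from Lemma \ref{regular}(i).

For (R1), let $Z=Z(q)$ and $U=C(q)^+\cap\Gamma$. If $p$ is close to $Z$, then $q'=E(p,\theta_*(p))$ is close to $q$, and
\[
C(q')=C(q)^+\cap\{\ip{X-\gamma(p)}{\nu(p)}\ge0\}.
\]
Since $\Gamma$ meets $C(q')$ only in its boundary, the maximum points of $\ip\gamma{\nu(p)}$ on $U$ are exactly the points of $Z(q')=[p]$.
\end{proof}

\section{Construction of fillings from a ruling}

Now let $\cR$ be any ruling of $\Gamma$. We first construct the Gauss image of a filling, and then its support function.

\subsection{The Gauss image}
By (R1), $\II_p(\nu)\ge0$. Call a smooth unit normal field $\nu_0$ \emph{admissible} if
\[
\II(\nu_0)>0,\qquad \nu_0=\cos\theta_*\,\nu-\sin\theta_*\,\mu\quad\text{with }0<\theta_*(p)<\pi .
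\]
At each point the allowed angles form an open interval starting at $0$. By (R2) and compactness, admissible fields exist and can be taken arbitrarily close to $\nu$. They form a connected set.

Fix one. Put $\eta_0=\sin\theta_*\,\nu+\cos\theta_*\,\mu$, which is smooth, and
\[
\xi(p,\theta)=\cos\theta\,\nu_0+\sin\theta\,\eta_0,\qquad A=\{0\le\theta\le\theta_*(p)\}.
\]
Let $M=M(\cR,\nu_0)$ be the quotient of $A$ in which the points $(p,\theta_*(p))$, with $p$ in one contact set, are identified. By (R1) the relation is closed, so $M$ is compact Hausdorff. The image $\cS$ of $\{\theta=\theta_*\}$ is called the \emph{spine}. For $z\in M$, let $Z(z)\subset\Gamma$ be the set of first coordinates of the pairs over $z$. The maps
\[
G=\xi(p,\theta),\qquad h=\ip{\gamma(p)}{\xi(p,\theta)}
\]
descend to $M$.

For $\theta<\theta_*$, the vector $\xi$ is a combination $a\nu_0+b\nu$ with $a>0$ and $b\ge0$. So $\II_p(\xi)>0$, and $G$ is a smooth immersion on $M\setminus\cS$.

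\begin{lemma}\label{chart}
The map $G:M\to\Sp^n$ is a local homeomorphism near $\cS$. Every point of $M$ has a neighborhood $O$, with an associated compact set $U\subset\Gamma$, such that for $z\in O$
\begin{equation}\label{localmax}
h(z)=\max_U\ip{\gamma}{G(z)},
\end{equation}
and the set of maximum points is $Z(z)\subset\operatorname{int}U$. If $O$ contains $(p,\theta_*(p))$ and $\theta$ is slightly larger than $\theta_*(p)$, then $p$ is not a maximum point of $\ip\gamma{\xi(p,\theta)}$ on $U$.
\end{lemma}

\begin{proof}
Off the spine, take for $U$ a small ball about $p$. Now let $Z$ be a contact set. By (R2),
\begin{equation}\label{strict}
\ip{\gamma(p')-\gamma(p)}{\nu_0(p)}<0
\end{equation}
for distinct $p,p'\in Z$. Since $\II(\nu_0)>0$, the same holds for all distinct $p,p'\in\Gamma$ that are close to each other. By compactness, \eqref{strict} holds for all distinct $p,p'$ in a small compact neighborhood $U$ of $Z$. Condition (R1) remains true when $U$ is shrunk. Let $V\subset U$ be an open neighborhood of $Z$ on which it applies.

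For $p\in V$ and $\theta<\theta_*(p)$, it follows from (R1), \eqref{strict} and $\xi=a\nu_0+b\nu$ that $p$ is the only maximum point of $\ip\gamma{\xi(p,\theta)}$ on $U$. For $\theta=\theta_*(p)$ the maximum points form $[p]$.

Next let $\theta=\theta_*(p)+\tau$ with $0<\tau<\pi/2$, so that $\xi=\cos\tau\,\nu+\sin\tau\,\mu$. We claim that $p$ is not a maximum point. If there is $p'\in[p]\setminus\{p\}$, then $\ip{\gamma(p')-\gamma(p)}{\xi}>0$ by (R2). Otherwise $\II_p(\nu)$ has a null vector by (R3). On this vector $\II_p(\mu)$ is negative by (R2), and hence so is $\II_p(\xi)$. This proves the claim.

Let $D\subset\Sp^n$ be a small open ball about $\nu(Z)$. For $\xi\in D$, every maximum point $p$ of $\ip\gamma\xi$ on $U$ lies in $V$, and $\xi=\xi(p,\theta)$ with $\theta$ close to $\theta_*(p)$. By the claim, $\theta\le\theta_*(p)$. So the open set
\[
\{(p,\theta)\in A:\ p\in V,\ \xi(p,\theta)\in D\}
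\]
consists exactly of the pairs for which $\xi(p,\theta)\in D$ and $p$ maximizes $\ip\gamma{\xi(p,\theta)}$ on $U$. It is saturated, it maps properly onto $D$, and its fibers over $D$ are the points of $M$. Hence $G$ maps its image $O\subset M$ homeomorphically onto $D$.
\end{proof}

We give $M$ the smooth structure and the metric $\sigma$ pulled back by $G$. Then $M$ is a compact manifold with boundary $\Gamma=\{\theta=0\}$ and no closed component. The curves $\theta\mapsto(p,\theta)$ are unit speed geodesics, and a prime will denote $\partial_\theta$.

\subsection{The support function}
Call a function $u$ on $M$ \emph{convex} if locally, viewed on $\Sp^n$, its homogeneous extension of degree one is convex. Call it \emph{strictly convex} if $u-c$ is convex for some constant $c>0$. For smooth $u$ these conditions mean that
\[
r[u]:=\nabla^2u+u\,\sigma
\]
is nonnegative, respectively positive definite. If $r[u]>0$, then $X_u=\nabla u+uG$ is a strictly locally convex immersion with outer normal $G$, because $dX_u=r[u]\circ dG$.

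By \eqref{localmax}, $h$ is convex. Off the spine it is smooth and $\nabla h+hG=\gamma(p)$. There $r[h]$ is the pullback of $\II_p(\xi)$ under $(p,\theta)\mapsto p$, so its kernel is spanned by $\partial_\theta$. In particular $h''+h=0$.

Let $\cH(\cR,\nu_0)$ be the set of smooth functions $u$ on $M$ with $r[u]>0$, such that $u=h$ and $\nabla u=\nabla h$ on $\Gamma$. It is a convex set, and $X_u$ is a filling of $\Gamma$ for each of its elements.

We mollify functions as follows. Away from $\Gamma$, a rotation of $\Sp^n$ close to the identity lifts through $G$ to an isometry close to the identity. Averaging a function over these lifts, against a smooth bump function on $SO(n+1)$, produces a smooth function. This preserves the convexity of $u-c$. The averages converge uniformly, and in $C^2$ where $u$ is smooth.

\begin{prop}\label{sufficient}
The set $\cH(\cR,\nu_0)$ contains functions arbitrarily close to $h$ in the uniform norm.
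\end{prop}

\begin{proof}
\emph{Step 1. Raising $h$ along the spine.} With $O$ and $U$ as in Lemma \ref{chart}, put
\begin{equation}\label{twopoint}
h_\epsilon(z)=\max_{p',p''\in U}\Big\{\tfrac12\ip{\gamma(p')+\gamma(p'')}{G(z)}+\epsilon\,|\gamma(p')-\gamma(p'')|^2\Big\}.
\end{equation}
Cover $M$ by the interiors of finitely many compact sets $O_i'\subset O_i$. For $z\in O_i'\cap O_j'$ we have $\ip\gamma{G(z)}\le h(z)-c$ on $U_i\setminus\operatorname{int}U_j$, with a uniform $c>0$. So for small $\epsilon$ the maximizing pairs lie in $U_i\cap U_j$, and \eqref{twopoint} defines a single function on $M$. It is convex, being locally a maximum of support functions of balls, and $h_\epsilon\ge h$.

Fix $0<\theta_0<\min\theta_*$. For $z=(p,\theta)$ with $\theta\le\theta_0$, the maximum in \eqref{localmax} is unique and nondegenerate. Hence
\[
\ip{\gamma(p')-\gamma(p)}{G(z)}\le-c\,|\gamma(p')-\gamma(p)|^2\quad\text{for }p'\in U,
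\]
uniformly. We fix $\epsilon>0$ so small that $h_\epsilon=h$ on $\{\theta\le\theta_0\}$.

On the other hand, $h_\epsilon>h$ on $\cS$. This is clear when $Z(z)$ contains two points, whose images differ by (R2). If $Z(z)=\{p\}$, take a curve $p_t$ in $\Gamma$ through $p$ whose velocity is a null vector of $\II_p(\nu)$. For the pair $(p_t,p_{-t})$, the first term in \eqref{twopoint} is $h(z)+o(t^2)$, while the second is at least $c\epsilon t^2$.

We can therefore choose a smooth function $\theta_1$ on $\Gamma$, with $\theta_0<\theta_1<\theta_*$, such that $h_\epsilon-h\ge c_1>0$ on $\{\theta=\theta_1\}$. Let $\delta>0$ be small. Mollifying $h_\epsilon$ and adding a small positive constant gives a smooth strictly convex function $h_1$ on $\{\theta\ge\theta_0/2\}$ with $|h_1-h_\epsilon|<\delta$.

\emph{Step 2. Matching the boundary.} Off the spine, $v_1=h_1-h$ is smooth and $v_1''+v_1>0$. For each $p$, let $\lambda$ solve $\lambda''+\lambda=0$ with the Cauchy data of $v_1$ at $\theta_1$. Since $\theta_1<\pi$, we have $\lambda\le v_1$ on $[\theta_0,\theta_1]$. Thus $\lambda(\theta_0)\le\delta$ and $\lambda(\theta_1)\ge c_1-\delta$. For small $\delta$,
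\[
\lambda(0)\sin(\theta_1-\theta_0)=\lambda(\theta_0)\sin\theta_1-\lambda(\theta_1)\sin\theta_0<0 .
\]

Choose a smooth positive function $g$ on $\{\theta\le\theta_1\}$ which equals $v_1''+v_1$ near $\theta=\theta_1$, and whose integral in $\theta$ is uniformly small. Solve $v_2''+v_2=g$ with the same Cauchy data at $\theta_1$. Then $v_2=v_1$ near $\theta=\theta_1$, and $v_2<0$ on $\Gamma$.

Let $m(a,b)=\frac12(a+b)+\omega(a-b)$, where $\omega$ is smooth and convex and equals $|x|/2$ outside a small interval. Then $m$ is convex, $m_a,m_b\ge0$, $m_a+m_b=1$, and $m\ge m_aa+m_bb$. Consequently $v=m(v_2,\delta\theta^2)$ satisfies
\[
v''+v\ge m_a\,g+m_b\,\delta(2+\theta^2)>0\qquad\text{on }\{\theta\le\theta_1\}.
\]
It equals $\delta\theta^2$ near $\Gamma$ and $v_1$ near $\theta=\theta_1$. Extend it by $v_1$ to the rest of $M$.

\emph{Step 3. Conclusion.} Put $u=h+tv$ with $t>0$ small. On $\{\theta\ge\theta_1\}$ we have $u=(1-t)h+th_1$, which is strictly convex. On the compact set $\{\theta\le\theta_1\}$ the form $r[h]$ is nonnegative with kernel spanned by $\partial_\theta$, and $r[v](\partial_\theta,\partial_\theta)=v''+v>0$. So $r[u]>0$ there when $t$ is small.

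Thus $u$ is strictly convex on $M$ and smooth off $\cS$, and it has the required boundary data. Finally, replace $u$ by $\chi\hat u+(1-\chi)u$, where $\hat u$ is a fine mollification, $\chi=1$ near $\cS$, and $\chi=0$ near $\Gamma$. Since $\hat u\to u$ in $C^2$ on the support of $\nabla\chi$, the result belongs to $\cH(\cR,\nu_0)$.
\end{proof}

\section{Classification and existence}

By Proposition \ref{necessary}, a filling with ruling $\cR$ and boundary normal $\nu_0$ is parametrized by $M(\cR,\nu_0)$, compatibly with the Gauss maps. It then equals $X_u$, where $u=\ip XG\in\cH(\cR,\nu_0)$. The converse also holds.

\begin{lemma}\label{unique}
For every $u\in\cH(\cR,\nu_0)$, the ruling of $X_u$ is $\cR$.
\end{lemma}

\begin{proof}
Along $\Gamma$ we have $\ip{dX_u(\partial_\theta)}{\eta_0}=r[u](\partial_\theta,\partial_\theta)>0$, so the inward conormal of $X_u$ is $\eta_0$. Let $\tilde\cR$ be the ruling of $X_u$, with angle function $\tilde\theta_*$. Then $M$ is both $M(\cR,\nu_0)$ and $M(\tilde\cR,\nu_0)$. In either description, $\theta\mapsto(p,\theta)$ is the lift of the great circle $\xi(p,\cdot)$ starting at $p$. It suffices to prove $\theta_*=\tilde\theta_*$, since the contact sets are then the same fibers.

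The two rulings now play symmetric roles, so suppose $\tilde\theta_*(p)<\theta_*(p)$. Let $z=(p,\tilde\theta_*(p))$. With respect to $\cR$ we have $Z(z)=\{p\}$ and $\II_p(G(z))>0$. By (R3) for $\tilde\cR$, the geodesic from some other point $p'\ne p$ reaches $z$ at time $\tilde\theta_*(p')<\pi$, and
\[
\ip{\gamma(p')}{G(z)}=\ip{\gamma(p)}{G(z)}=h(z).
\]
Along this geodesic, $w=h-\ip{\gamma(p')}{G}$ satisfies $w''+w\ge0$ in the sense of distributions. It vanishes near the initial point and at $z$. The length is less than $\pi$, so $w\equiv0$.

By the last assertion of Lemma \ref{chart}, $w$ would be positive just beyond $\theta_*(p')$. Hence $\tilde\theta_*(p')\le\theta_*(p')$. But then $p'\in Z(z)=\{p\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{sufficient} and Lemma \ref{unique}, every ruling is the ruling of a filling.

Next, the ruling is locally constant on the space of fillings. Let $X$ be a filling parametrized by $M=M(\cR,\nu_0)$. Turning $\nu_0$ slightly further from $\nu$ gives a manifold $M^+$ containing $M$ in its interior. If a filling $\tilde X$ is $C^2$-close to $X$, its Gauss map is $\tilde G=G\circ F$, where $F:M\to M^+$ is an embedding close to the inclusion. For $p\in\Gamma$, the vector $\tilde\nu_0(p)=\tilde G(p)$ is normal to $\Gamma$ at $p$, so $F(p)$ lies on the geodesic belonging to $p$. Thus $F(M)=M(\cR,\tilde\nu_0)$, and $\tilde X$ has ruling $\cR$ by Lemma \ref{unique}.

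Since $\cH(\cR,\nu_0)$ is convex and nonempty, the fillings with ruling $\cR$ and boundary normal $\nu_0$ lie in a single deformation class. A small perturbation of a filling near $\Gamma$, keeping $\Gamma$ fixed, produces any prescribed nearby boundary normal. So this class is a locally constant function of $\nu_0$. The admissible fields form a connected set, so the class depends only on $\cR$. This proves the bijection, and Proposition \ref{necessary} gives the topological description.

Finally, take $u\in\cH(\cR,\nu_0)$ with $u\le h+\delta$, and let $a$ be a unit vector. The maximum of $\ip{X_u}{a}$ is attained either on $\Gamma$ or at a point where $G=a$. At such a point it equals $u\le\max\ip\gamma a+\delta$. So $X_u$ lies within distance $\delta$ of the convex hull of $\gamma(\Gamma)$. In particular it lies in the unit ball if $\gamma(\Gamma)$ does and $\delta$ is small, which settles the case $K=-1$.
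\end{proof}

\begin{proof}[Proof of Corollary \ref{pde}]
A solution of \eqref{plateau} is a filling, and a filling is a subsolution for all small $\psi$. So (i) follows from Theorem \ref{main} and (A). For (ii), by (B), we must show that the stated rulings exist exactly when some filling is a radial graph over $\Omega$, convex with respect to the normal pointing away from the origin.

Let $X$ be such a graph, so that $\ip XG>0$. Its space of contact sets is connected because $M$ is. Suppose $\ip{\gamma(p)}{\nu(p)}\le0$. Then the half-space $\{\ip x{\nu(p)}\ge0\}$ cuts a cap out of the maximal cap through $p$. The origin is interior to the base of this cap, since $\ip XG>0$ along its boundary. So $\Omega$ contains an open hemisphere, a contradiction. Hence $\ip{\gamma(p)}{\xi(p,\theta)}>0$ for $0\le\theta\le\theta_*(p)$. It follows that $\partial_\theta\xi$ is never tangent to the cone over $\partial\Omega$. So $\mu$ points to the same side of this cone as $\eta$ does.

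Conversely, given such a ruling, take $\nu_0$ close to $\nu$ and $u$ close to $h$. Then $\ip{X_u}{G}=u>0$, so radial projection immerses $M$ in $\Sp^n$. It maps $\Gamma$ diffeomorphically onto $\partial\Omega$, with $M$ on the side of $\Omega$. Gluing $\Sp^n\setminus\Omega$ to $M$ gives a connected covering of $\Sp^n$, which has one sheet. Hence $X_u$ is a radial graph over $\Omega$.
\end{proof}

\section{A finite criterion for space curves}

Let $\gamma$ be a closed curve in $\R^3$, parametrized by arc length. In this section a prime on $\gamma$ denotes its derivative. Every ruling has $\mu=\nu\times\gamma'$ for exactly one orientation of the curve. We fix an orientation and consider the rulings of this form.

\subsection{Tips, triangles and bands}
A \emph{chord} is a pair of points $p_1,p_2$ with a unit vector $\nu$ such that one plane with normal $\nu$ is tangent to $\gamma$ at both points, and
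\[
\ip{\gamma''(p_i)}{\nu}<0,\qquad \ip{\gamma(p_j)-\gamma(p_i)}{\nu\times\gamma'(p_i)}>0\qquad\text{for }\{i,j\}=\{1,2\}.
\]
A \emph{triangle} consists of three points which pairwise form chords, its \emph{sides}, with the same $\nu$. The three points cannot be collinear. A \emph{tip} is a point of nonzero curvature at which the torsion vanishes and has negative derivative. At a tip we let $\nu$ be the binormal. Equivalently, $\ip\gamma\nu$ has a maximum of order exactly four there, and $\ip{\gamma''}{\nu\times\gamma'}>0$.

As $\nu$ varies near a chord, $\ip\gamma\nu$ has nondegenerate local maxima near $p_1$ and $p_2$. The difference of their values has gradient $\gamma(p_2)-\gamma(p_1)\ne0$. So the chords form a one-dimensional manifold, swept out by the solutions of
\begin{equation}\label{ode}
\dot\nu=\big(\gamma(p_2)-\gamma(p_1)\big)\times\nu,\qquad
\dot p_i=-\frac{\ip{\gamma'(p_i)}{\dot\nu}}{\ip{\gamma''(p_i)}{\nu}} .
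\end{equation}
By the definition of a chord, $\dot p_1>0>\dot p_2$.

At a side $\{p_1,p_2\}$ of a triangle $\{p_1,p_2,p_3\}$, the height of the local maximum near $p_3$ above the plane of the chord has derivative $\ip{\gamma(p_3)-\gamma(p_1)}{\dot\nu}\ne0$. We call the direction in which this height becomes negative the \emph{outside} of that side.

A \emph{band} is an open arc of chords, whose points $p_1,p_2$ trace two disjoint open arcs of the curve, and which at each end converges either to a tip or, from the outside, to a side of a triangle.

A \emph{tiling} is a finite set of tips, triangles and bands with two properties.
\begin{itemize}
\item[(T1)] The ends of the chosen bands are precisely the chosen tips and the sides of the chosen triangles, each occurring once.
\item[(T2)] Each point of the curve belongs to exactly one chosen tip, chosen triangle, or chord of a chosen band.
\end{itemize}

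We need one observation about tips. On a short closed arc $U$ about a tip, and for $\nu$ near its binormal, $H=\ip\gamma\nu$ has negative fourth derivative. If $(p_1,p_2,\nu)$ is a chord with $p_1,p_2\in U$, Hermite interpolation gives
\begin{equation}\label{hermite}
H(s)-H(p_1)=\tfrac1{24}H^{(4)}(\bar s)\,(s-p_1)^2(s-p_2)^2
\end{equation}
for some $\bar s\in U$. So $p_1$ and $p_2$ are the only maximum points of $H$ on $U$. Turning $\nu$ about $\gamma'(p_1)$ toward $\nu\times\gamma'(p_1)$ lifts $p_2$ above $p_1$. Hence $p_1$ belongs to at most one such chord.

\subsection{Proof of Theorem \ref{finite}}
A generic curve has finitely many tips and triangles. By \eqref{ode} and the observation above, at most one path of chords leaves each tip, or each side toward its outside. A band is therefore determined by its two ends, and there are finitely many bands.

Given a tiling, take its tips, triangles and chords as the contact sets. The field $\nu$ is continuous. Indeed, the two sides of a tip are covered by the band ending there, and the two sides of a vertex of a triangle are covered by the two adjacent band ends. Conditions (R2) and (R3) hold by definition. Condition (R1) holds at a chord by nondegeneracy, at a triangle because the bands lie outside it, and at a tip by \eqref{hermite}. So we obtain a ruling.

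Conversely, consider a ruling. By (R1), each point of a contact set has even order of contact with the corresponding plane. By genericity and (R3), a contact set consists of one point of order four, or of two or three points of order two. By (R2) it is a tip, a chord or a triangle.

Remove the finitely many points belonging to the tips and triangles of the ruling. On the remaining set, (R1) shows that exchanging the two points of each chord is a continuous involution. It has no fixed point, and it reverses orientation by \eqref{ode}. An orientation reversing involution of an arc or a circle has a fixed point. So the remaining set consists of open arcs, which are exchanged in pairs. By (R1), the chords of each pair converge at each end either to a tip or, from the outside, to a side of a triangle. Thus each pair is a band.

A tip is adjacent to two ends of arcs, and so to one end of a band. A triangle is adjacent to six ends of arcs, and so to three ends of bands. These three lie at different sides, because each side has only one outside direction. So (T1) and (T2) hold.

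These two constructions are inverse to each other, and Theorem \ref{main} gives the asserted bijection. The space of contact sets is a graph with $n_1$ vertices of degree one and $n_3$ vertices of degree three. Its Euler characteristic is $(n_1-n_3)/2$. The filling is homotopy equivalent to this graph, is orientable, and has one boundary component. Hence $(n_1-n_3)/2=1-2g$, which is \eqref{bose}.\qed

\section{Boundaries with nonvanishing torsion}

Formula \eqref{bose} suggests building a surface from triangles and bands alone. We construct a Y-shaped junction, and then join copies of it by thin strips. Recall that a curve has positive torsion if $\det(\gamma',\gamma'',\gamma''')>0$. This condition is open in the $C^3$ topology and does not depend on the parametrization.

\subsection{The junction}
Call a plane curve a \emph{spiral} if its signed curvature $k$ satisfies $dk/ds>0$. This does not depend on the direction of travel. If $c$ is a unit speed plane curve, its lift $(c,-|c|^2/2)$ to the paraboloid $P=\{x_3=-(x_1^2+x_2^2)/2\}$ satisfies $\det(\gamma',\gamma'',\gamma''')=dk/ds$. So spirals lift to curves of positive torsion.

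\begin{lemma}\label{smoothing}
Let a $C^1$ curve consist of two spirals, each smooth up to a common point at which the curvature jumps upward. Then the curve can be changed into a smooth spiral by a $C^1$-small modification in an arbitrarily small neighborhood of that point.
\end{lemma}

\begin{proof}
Write the curve as a graph $y(x)$ with $y'(0)=0$. A smooth graph is a spiral if and only if $y'''>3y'y''^2/(1+y'^2)$. In our case $y'''$ has a positive point mass at $0$, and its one-sided limits there are positive. So on a small interval $|x|\le a$ we have $y'''\ge2c>0$ as a distribution, while $3\sup|y'|\sup|y''|^2<c$. These bounds persist under mollification. Splice a fine mollification into $y$ with a cutoff function whose derivative is supported in $a/4\le|x|\le a/2$, where the convergence is in $C^3$.
\end{proof}

Take a smooth convex body in the plane, $C^2$-close to the unit disc, whose boundary is a spiral on its left half. Place it far out on the positive $x_1$-axis. Move it and its rotations by $\pm2\pi/3$ toward the origin until they first touch. We obtain three mutually tangent bodies $D_1,D_2,D_3$, numbered counterclockwise, which enclose a curvilinear triangle $\Delta$ with three cusps. Let $W_i$ be a short arc of $\partial D_i$ which continues $\partial\Delta\cap\partial D_i$ beyond the cusp $D_{i-1}\cap D_i$, indices being taken modulo $3$. We call $W_i$ a \emph{whisker}.

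Consider the $C^1$ curve $c_i$ that runs inward along $W_i$, then along $\partial\Delta\cap\partial D_i$ with $\Delta$ on its left, and then outward along $W_{i+1}$. It consists of two spirals. Where they meet, the curvature jumps from about $-1$ to about $+1$.

The parallel curve at a small distance $w$ to the right of $c_i$ has curvature $k/(1+wk)$, which is increasing in $k$. So it too consists of two spirals with an upward jump. The three parallel curves, together with three normal segments at the free ends of the whiskers, bound an embedded Y-shaped neighborhood of $\Delta$. Apply Lemma \ref{smoothing} on a scale much smaller than $w$, and lift to $P$.

For every small $w>0$ we obtain a junction $Y_w\subset P$ whose three sides have positive torsion. As $w\to0$ it shrinks to the lift of $\Delta\cup W_1\cup W_2\cup W_3$, which we call its \emph{core}. Near the free end of each whisker, the two sides converge smoothly to the whisker.

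\subsection{The strips}
The next lemma is a simple instance of convex integration; compare \cite{Gr,Li}.

\begin{lemma}\label{join}
Given germs of curves of positive torsion at two points, and a path between these points, there is a curve of positive torsion which extends both germs and lies in any prescribed neighborhood of the path.
\end{lemma}

\begin{proof}
If $\gamma'=\varrho T$ with $\varrho>0$ and $|T|=1$, then $\det(\gamma',\gamma'',\gamma''')=\varrho^3\det(T,T',T'')$. So we need $T$ to have positive geodesic curvature on $\Sp^2$.

Identify the unit tangent bundle of $\Sp^2$ with $SO(3)$. Travelling along a circle of geodesic curvature $1$ or $2$ is right multiplication by one of two distinct periodic one-parameter subgroups. These generate $SO(3)$ as a semigroup. So any two unit tangent vectors are joined by a $C^1$ chain of circular arcs of positive curvature. In a gnomonic chart such a chain is locally the graph of a uniformly convex function, so it can be smoothed keeping its curvature positive.

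In particular there is a closed curve $L$ of positive curvature whose convex hull contains the origin in its interior. Let $T$ begin with the tangent indicatrix of the first germ, pass to $L$, run $m$ times around $L$, and end with the indicatrix of the second germ.

Every vector $a$ can be written as $\int_L\beta T$, where $\beta\ge0$ is a combination of finitely many fixed bump functions and $\int\beta\le C|a|$. Let $\varrho$ be the given speed very near the two ends, and a very small positive function elsewhere. On the $j$th turn around $L$, add a function $\beta$ chosen so that $\gamma$ ends that turn at the $j$th point of a fine subdivision of the path. On the last turn choose $\beta$ so that $\gamma$ has the correct endpoint. For large $m$ the curve stays in the prescribed neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Suppose first that $\chi(M)<0$. Then $M$ is the oriented thickening of a finite trivalent graph with a cyclic order at each vertex. Place disjoint translates of the core in $\R^3$, one for each vertex. Label the whiskers by the half-edges in counterclockwise order. For each edge, join the two corresponding whiskers by Lemma \ref{join}, avoiding the triangles. After a $C^3$-small perturbation of the connecting arcs, they are simple, mutually disjoint, and meet the cores only at their ends.

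Let $e(s)$ be one of the resulting edge curves, including its two whiskers. Its curvature does not vanish. So it has a unit normal field $\nu$ with $\ip{e''}{\nu}<0$ which equals the upward normal of the paraboloids along the whiskers; this follows by a partition of unity, the condition being convex. Put $\eta=\nu\times e'$ and
\[
X(s,t)=e(s)+t\,\eta(s)-t^2b(s,t)\,\nu(s).
\]
Along $t=0$, this surface is strictly convex with outer normal $\nu$ if and only if
\[
-2\,b(s,0)\,\ip{e''}{\nu}>\ip{\eta'}{\nu}^2 .
\]
Near the whiskers the paraboloids have this form. The inequality is convex in $b$ and holds for large $b$, so $b$ extends along all of $e$. We obtain a positively curved strip which agrees with the paraboloids near its ends.

Near the free ends of the whiskers, the sides of $Y_w$ are graphs $t=t_\pm(s)$, with $\pm t_\pm>0$ and $t_\pm=O(w)$ in $C^3$. Extend $t_\pm$ along the connecting arc by interpolating with $\pm w$. The curves $X(s,t_\pm(s))$ converge to $e$ in $C^3$ as $w\to0$, so they have positive torsion for small $w$.

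The junctions and the strips $\{t_-\le t\le t_+\}$ form a smooth surface of positive curvature whose boundary has positive torsion. For small $w$ it is embedded, because it is a thin neighborhood of an embedded complex in an immersed surface. It is oriented by its outer normal, so it is the oriented thickening of the given graph. Hence it is diffeomorphic to $M$.

The only remaining case is the annulus. Here Lemma \ref{join} and a small perturbation give a simple closed curve $e$ of positive torsion. Take the strip $|t|\le w$ along $e$, with $\nu=-e''/|e''|$ and $b$ a large constant.
\end{proof}

\end{document}
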